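\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\CP{\mathbb P}
\newcommand\TT{\mathbb T}
\newcommand\eps{\varepsilon}
\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\cH{\mathcal H}
\newcommand\cA{\mathcal A}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title{Amoebas and the discriminant of special Lagrangian\\ fibrations on Calabi--Yau hypersurfaces}
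\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider the Ricci-flat metric on the hypersurface $Z_0\cdots Z_{n+1}+tF=0$ in $\CP^{n+1}$, where $n\ge3$ and $F$ is general. We prove that for every small $t$, no special Lagrangian fibration in the vanishing class has a discriminant of codimension two. Thus the classical form of the Strominger--Yau--Zaslow conjecture fails for the quintic threefold, in the way predicted by Joyce: singular fibers are forced over the whole amoeba of a plane curve. The proof rests on a description of the Ricci-flat metric near a vertex of the limiting discriminant, at the scale of the torus fibers.
\end{abstract}

\tableofcontents

\section*{Introduction}
Let $n\ge3$, let $F$ be a homogeneous polynomial of degree $n+2$, and consider the maximally degenerate family
\begin{equation}\label{eq:family}
X_t=\{Z_0\cdots Z_{n+1}+tF=0\}\subset\CP^{n+1},\qquad 0<|t|\ll1.\tag{$\star$}
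\end{equation}
We always assume that $F$ is \emph{admissible} in the sense of \cite{HJMM}: its restriction to each intersection of coordinate hyperplanes is non-zero and has smooth zero locus. This covers both a general $F$ and the Fermat polynomial. Let $\omega_t\in c_1(\mathcal O(1))$ be the Ricci-flat K\"ahler form of $X_t$. Near the point $[1:0:\dots:0]$, the equations $|Z_j/Z_0|=|t|^{1/(n+1)}$, $1\le j\le n$, cut out a torus in $X_t$. Its homology class $\gamma$ is the \emph{vanishing class}.

The Strominger--Yau--Zaslow conjecture \cite{SYZ} asks for a fibration of $X_t$ by special Lagrangian tori of class $\gamma$, with some singular fibers. In the classical formulation, which is the starting point of \cite{MPS}, the singular fibers lie over a subset of codimension two of the base. For the quintic threefold this subset should be a graph.

Weaker versions of this picture are known to hold. The quintic has topological and piecewise smooth Lagrangian fibrations whose discriminant is a graph \cite{Gro01,Rua}. Following Kontsevich and Soibelman \cite{KS} and Nicaise, Xu and Yu \cite{NXY}, Mazzon and Pille-Schneider \cite{MPS} constructed a non-archimedean fibration of the quintic which is singular along the expected graph. The limiting real Monge--Amp\`ere metric of \eqref{eq:family} is smooth outside codimension two \cite{HJMM,AHJMM}. Finally, special Lagrangian tori fill all but an arbitrarily small fraction of the volume of $X_t$ \cite{Li22,HJMM}, a result recently extended to all maximal degenerations \cite{BL,Li26}. None of this describes the special Lagrangian tori near the discriminant.

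Joyce \cite{Joy} argued that the classical picture should break down there. From $U(1)$-invariant local models and dimension counts, he predicted that for a generic K\"ahler metric on a threefold the discriminant has codimension one. Gross \cite{Gro00} and Morrison \cite{Mor} suggested that it is made of amoebas. A genericity argument says nothing about the particular metric $\omega_t$, and the prediction remained open for \eqref{eq:family}. Our main result establishes it, in every dimension $n\ge 3$. Here $\dim$ denotes topological dimension.

\begin{thmx}\label{thmA}
There is $t_0=t_0(F)>0$ such that the following holds for $0<|t|<t_0$. Let $\mathcal Z\subset X_t$ be a closed subset whose complement is a smooth fiber bundle, with fibers compact connected special Lagrangian submanifolds of class $\gamma$. Then $\dim \mathcal Z\ge 2n-1$.

In particular, let $\rho:X_t\to B$ be a continuous map to a metric space, with fibers of dimension at most $n$. If $\rho$ is a smooth fibration by special Lagrangian tori of class $\gamma$ outside a closed subset $\Gamma\subset B$, then $\dim\Gamma\ge n-1$.
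\end{thmx}

No regularity of $\rho$ along $\Gamma$ and no local model for the singular fibers is assumed. The price is that we must understand $\omega_t$ near the discriminant, at a scale where the fibers have not collapsed. Put
\[
P(z_1,z_2)=F(1,z_1,z_2,0,\dots,0),\qquad S=\{P=0\}\subset(\C^*)^2,
\]
and let $\cA=\Log(S)\subset\R^2$ be the amoeba of the curve $S$. Let $\Omega_t$ be the residue on $X_t$ of $dZ_1\wedge\dots\wedge dZ_{n+1}/(Z_1\cdots Z_{n+1}+tF)$, in the chart $Z_0=1$.

\begin{thmx}\label{thmB}
For small $t$ there is an open set $U_t\subset X_t$ identified with a domain in a hypersurface $\{uv=P_t(z)\}$, where $u,v\in\C$ and $z\in(\C^*)^{n-1}$, with the following property. There exist
\begin{itemize}
\itemsep0pt
\item quadratic forms $Q_t$ on $\R^2$, lying in a compact set of positive definite forms;
\item matrices $M_t\in\GL_{n-3}(\R)$ tending to $0$, and numbers $E_t\asymp\log\log(1/|t|)$;
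\item a K\"ahler potential $\Phi_t$ on $U_t$ for a constant multiple of $\omega_t$,
\end{itemize}
such that, writing $x_j=\log|z_j|$, $\hat x=(x_3,\dots,x_{n-1})$ and
\[
\cH_t=Q_t(x_1,x_2)+|M_t\hat x|^2+E_t^{-2}\big(\log\max\{|u|,|v|,1\}\big)^2,
\]
for each $R$ the domain $U_t$ eventually contains the whole region $\{\cH_t\le R\}$, and uniformly on this region
\[
\Phi_t-\cH_t\to0,\qquad P_t\to P,\qquad \Omega_t=\pm(1+o(1))\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_{n-1}}{z_{n-1}}\wedge\frac{du}{u}.
\]
\end{thmx}

So an $(n-2)$-torus collapses, while the torus of $(z_1,z_2)$ keeps a bounded shape and still sees the curve $S$. The collapse is realized by the map
\[
\pi_t=(z_1,z_2,w_0,\hat w):U_t\to(\C^*)^2\times\R\times\R^{n-3},\qquad w_0=\frac{\log^+|u|-\log^+|v|}{E_t},\quad \hat w=M_t\hat x.
\]
In this chart we can locate the singular fibers exactly. By a \emph{special Lagrangian cycle} we mean a special Lagrangian integral current in $X_t$ without boundary, with connected support and of class $\gamma$. We call it \emph{smooth} if it is an embedded submanifold of multiplicity one.

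\begin{thmx}\label{thmC}
Suppose that, along a sequence $t\to0$, each point $p\in X_t$ lies on a special Lagrangian cycle $L_p$ depending weakly continuously on $p$. Let $\mathcal Z_t$ be the set of $p\in U_t$ such that $L_p$ is not a smooth torus. Then $\pi_t(\mathcal Z_t)$ converges, in the local Hausdorff sense, to $\Log^{-1}(\cA)\times\{0\}\times\R^{n-3}$.
\end{thmx}

We do not decide whether $X_t$ has a global special Lagrangian fibration with a discriminant of codimension one. The results say what such a fibration must look like.

To prove Theorem~\ref{thmB}, we start from the known convergence of the potentials to the non-archimedean solution and descend through about $\log\log(1/|t|)$ scales. At each scale the potential is close to a quadratic model. The equation $uv=P$ makes the model drift, and the drift has a sign. This sign keeps the iteration going and prevents the two-torus from degenerating, although $F$ has no symmetry.

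For Theorems~\ref{thmA} and~\ref{thmC}, we show that special Lagrangian cycles converge to curves which are holomorphic after a hyperk\"ahler rotation, possibly with boundary on $S$. A reflection argument excludes such a boundary along a smooth family. The winding numbers of $u$ and $v$ then prevent a smooth family from crossing $\{w_0=0\}$ over the amoeba.

\medskip
The paper is organized as follows. Section~\ref{sec:prelim} fixes coordinates and states the results we quote. Section~\ref{sec:real} analyses the limiting convex function near a vertex. Section~\ref{sec:metric} proves Theorem~\ref{thmB}. Section~\ref{sec:slag} proves Theorems~\ref{thmA} and~\ref{thmC}, and ends with a comparison with earlier work.

\section{Preliminaries}\label{sec:prelim}
We write $T=\log(1/|t|)$ and $w_+=\max\{w,0\}$. The letters $c,C$ denote positive constants independent of $t$, which may change from line to line.

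\subsection{The tropical limit}
Put $\xi_j=T^{-1}\log|Z_j|$. The essential skeleton of \eqref{eq:family} is
\[
\Sk=\Big\{\xi\in\R^{n+2}:\ \max_j\xi_j=0,\ \sum_j\xi_j=-1\Big\}.
\]
Let $\Delta=\{m\in\R^{n+2}_{\ge0}:\sum m_j=1\}$. The next statement combines the description of the non-archimedean Calabi--Yau metric in \cite[Theorem A and its proof]{HJMM}, its regularity \cite[Theorems B and 2.2]{AHJMM}, and the hybrid convergence of potentials \cite[Theorem 1.2]{Li25}.

\begin{theo}\label{thm:trop}
There is a continuous function $\Psi^*$ on $\partial\Delta$, invariant under permutations, such that $\Psi(\xi)=\max_{m\in\partial\Delta}(\langle m,\xi\rangle-\Psi^*(m))$ has the following properties.
\begin{enumerate}
\itemsep0pt
\item For $\xi\in\Sk$ the maximizer $m(\xi)$ is unique, and $m:\Sk\to\partial\Delta$ is a homeomorphism.
\item In the coordinates $(\xi_j-\xi_0)_{1\le j\le n}$, the subset $\Pi\subset\Sk$ where $\xi_{n+1}=\min_j\xi_j$ is a convex polytope. We have $m_{n+1}=0$ on $\Pi$. In the interior of $\Pi$, the function $\Psi-\xi_0$ is smooth and has constant positive Hessian determinant.
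\item The Hermitian metric $\|\cdot\|_t$ on $\mathcal O(1)|_{X_t}$ with curvature $\omega_t$ can be normalized so that $-T^{-1}\log\|Z_0\|_t=\Psi(\xi)-\xi_0+o(1)$, uniformly on $X_t\setminus\{Z_0=0\}$.
\end{enumerate}
\end{theo}

\subsection{Coordinates near a vertex}
Fix $\xi^\circ\in\Sk$ with
\[
0=\xi^\circ_0=\xi^\circ_1=\xi^\circ_2>\xi^\circ_j>\xi^\circ_n=\xi^\circ_{n+1}\qquad(3\le j\le n-1).
\]
For $n=3$ this is the vertex $(0,0,0,-\frac12,-\frac12)$ of the discriminant graph. Set
\[
z_j=e^{-T\xi_j^\circ}Z_j/Z_0,\qquad z=(z_1,\dots,z_{n-1}),\qquad u=z_1\cdots z_n,\qquad v=-\frac{|t|}{t}z_{n+1}.
\]
Let $x=(\log|z_j|)_{j\le n-1}\in\R^{n-1}$, $\bar x=(x_1+x_2)/3$ and $l(x)=-\bar x+\frac12\sum_{j=3}^{n-1}(x_j-\bar x)$. Define
\[
a=\log|z_n|+l(x),\qquad b=\log|z_{n+1}|+l(x).
\]
Then $a-\log|u|$ and $b-\log|v|$ are linear forms in $x$, and $a+b=\log|uv|-(n+2)\bar x$.

The group $\mathfrak S_3$ permuting $Z_0,Z_1,Z_2$ fixes $a$ and $b$. It acts linearly on $x$, with fixed subspace $V=\{x_1=x_2=0\}$. We fix an invariant Euclidean norm on $\R^{n-1}$ and write $x=x'+x''$ with $x'\in V^\perp$, $x''\in V$. The convex function
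\[
N(x)=\frac{n+2}{2}\big(\max\{0,x_1,x_2\}-\bar x\big)
\]
is the maximum of three linear forms $N_1,N_2,N_3$. It depends only on $x'$, and $N(x)\asymp|x'|$. Let $Y$ be the union of the three hyperplanes $\{N_i=N_j\}$.

For a small fixed $\delta_0>0$, on the region where $|x|,a,b<2\delta_0T$ the equation of $X_t$ reads $uv=P(z_1,z_2)+O(e^{-cT})$. We apply the Morse lemma in $(u,v)$, with $z$ as a parameter. That is, we translate the critical point to the origin, write the remainder as a quadratic form with holomorphic coefficients close to those of $uv$, and factor it. This changes $u$ and $v$ by $O(e^{-cT})$. We keep the names $u,v$, and define $a,b$ from the new $u,v$ by the same linear forms. We obtain an open subset
\[
U_t=\{uv=P_t(z),\ |x|<\delta_0T,\ \max\{a,b\}<\delta_0T\}\subset X_t
\]
on which $P_t=P+O(e^{-cT})$, and on which $\Omega_t$ is $\pm(1+O(e^{-cT}))$ times the logarithmic form in Theorem~\ref{thmB}.

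The monomials $1,z_1^{n+2},z_2^{n+2}$ occur in $P$. Moreover $P$, $z_1\partial_1P$ and $z_2\partial_2P$ generate the unit ideal of the ring of Laurent polynomials, because $S$ is smooth. Hence, after decreasing $\delta_0$, we have on $U_t$
\begin{gather}
a+b\le 2N(x)+C,\qquad |a+b-2N(x)|\le C\ \text{ if }\operatorname{dist}(x,Y)\ge C,\label{eq:trop}\\
|P_t|+|z_1\partial_1P_t|+|z_2\partial_2P_t|\ge e^{-C(1+|x'|)}.\label{eq:smooth}
\end{gather}

Where $u\ne0$, the functions $(x,a)$ are the real parts of local holomorphic coordinates. We call this the \emph{$u$-chart}. The \emph{$v$-chart} is defined in the same way from $(x,-b)$. In holomorphic coordinates $\zeta$ we write $\MA(\Phi)=4^n\det(\partial^2\Phi/\partial\zeta_j\partial\bar\zeta_k)$. For a function of $\operatorname{Re}\zeta$, this is its real Hessian determinant. Finally, let $\cC=\{(x,a):a\ge N(x)\}\subset\R^n$.

\begin{lem}\label{lem:psi}
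For a suitable $\xi^\circ$, there exist a potential $\varphi$ on $U_t$ of a multiple of $\omega_t$, and a convex $\mathfrak S_3$-invariant function $\psi(x,a)\ge0$ on $\R^n$, non-decreasing in $a$ and with $\psi(0)=0$, such that:
\begin{enumerate}
\itemsep0pt
\item $T^{-2}\varphi-\psi(x/T,\max\{a,b\}/T)\to0$ uniformly on $U_t$;
\item in both charts $\MA(\varphi)=2^n|f_t|^2$, where $f_t=1+O(e^{-cT})$ is holomorphic;
\item near $0$, the function $\psi$ is $C^1$ and strictly convex on $\cC$, it is smooth with $\det D^2\psi=2^n$ in the interior of $\cC$, and $\partial_a\psi=0$ for $a\le N(x)$;
\item $\psi(x,0)\le C|x|^2$ for small $x\in V$.
\end{enumerate}
\end{lem}
\begin{proof}
Every $m\in\partial\Delta$ has a zero coordinate. By the rearrangement inequality, $\Psi(\xi)$ is therefore unchanged when a smallest coordinate of $\xi$ is replaced by $-\infty$. Define $(x,a)$ as functions of $\xi$ by substituting $\xi_j-\xi_0-\xi_j^\circ$ for $\log|z_j|$. Consider
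\[
\Psi(\xi_0,\dots,\xi_n,-\infty)-(\xi_0+\xi_1+\xi_2)/3
\]
as a function of $(x,a)$. Near the origin $\Pi$ coincides with $\cC$, and the $a$-derivative on $\Pi$ is $m_n$. On $\partial\cC$ we have $\xi_n=\xi_{n+1}$, so $m_n=m_{n+1}=0$ by symmetry and uniqueness. Convexity and monotonicity then make the function constant in $a$ below $\cC$. Its tangent plane at $0$ depends only on $x$. We subtract this plane and multiply by a constant to get $\psi$ satisfying (3).

Perform the same operations on $-T\log\|Z_0\|_t$, noting that affine functions of $x$ are pluriharmonic. Theorem~\ref{thm:trop}(3) gives (1). The Morse change of coordinates is harmless, as it alters $\max\{a,b,0\}$ by $o(1)$. Ricci-flatness gives (2) up to a constant factor. This factor tends to $1$ by continuity of the Monge--Amp\`ere operator under uniform limits, and we absorb it in $\varphi$. Finally, the possible points $\xi^\circ$ form an open subset of an affine space parallel to $V$. By Alexandrov's theorem, (4) holds for almost all of them.
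\end{proof}

\subsection{Regularity results}\label{sec:reg}
We use three facts on Alexandrov solutions of $\det D^2\chi=\mathrm{const}>0$, for which see \cite{Caf90,Fig}. If the contact set of a supporting plane is not a point, it has no extreme point in the interior of the domain. Strictly convex solutions are smooth. Solutions on all of $\R^n$ are quadratic polynomials (J\"orgens--Calabi--Pogorelov).

We also use Savin's small perturbation theorem \cite{Sav}, first applied to this subject in \cite{Li22}. Together with Schauder estimates it gives the following.

\begin{theo}\label{thm:savin}
Let $G$ be a positive definite quadratic form in $\operatorname{Re}\zeta$. Let $\Phi$ be smooth and plurisubharmonic on a ball of $\C^n$, with $\MA(\Phi)=|f|^2\MA(G)$ for a holomorphic function $f$. If $\delta=\sup|\Phi-G|+\sup|f-1|$ is small enough, then $\|\Phi-G\|_{C^k}\le C_k\delta$ on every smaller ball.
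\end{theo}
\noindent (The case of a general $f$ reduces to $f=1$ by a holomorphic change of one coordinate.)

\section{The real Monge--Amp\`ere equation near a vertex}\label{sec:real}
In this section we produce the first scale of our iteration.

\subsection{Statement}
\begin{prop}\label{prop:start}
For every $\eps>0$ there exist $\Lambda\in\GL_{n-1}(\R)$, $h>0$ and $0<s\le\eps$ with $h^n(\det\Lambda)^2=s^2$, such that $|x|\le\eps$ and $|x'|\le\eps s$ on $\{|\Lambda x|\le1\}$, and
\[
\big|h^{-1}\psi(\Lambda^{-1}y,sw)-|y|^2-w_+^2\big|\le\eps\qquad\text{for }|y|\le1,\ w\le1.
\]
\end{prop}
The point is that some sublevel sets of $\psi$ are much longer in the direction of $a$ than in that of $x'$. After normalizing them, the cone $\cC$ becomes almost a half-space. Degenerations of this kind are studied for general optimal transport maps in \cite{CT,CFT}. We give a direct argument for our case.

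\subsection{The shape of the sublevel sets}
For small $h$ let $K_h=\cC\cap\{\psi\le h\}$. Let $r(h)$ and $s(h)$ be the maxima of $|x'|$ and $a$ on $K_h$, and let $K''_h=\{x\in V:(x,0)\in K_h\}$. Averaging over $\mathfrak S_3$ and monotonicity in $a$ show that $K_h''$ is also the projection of $K_h$ to $V$. So $K_h$ lies in the box
\[
\cR_h=\{|x'|\le r(h)\}\times K_h''\times[0,s(h)].
\]

\begin{lem}\label{lem:sections}
We have $|\cR_h|\asymp h^{n/2}$ and $\cR_{h/2}\subset(1-c)\cR_h$. The set $K''_h$ is comparable to an ellipsoid centered at $0$, and $\psi\le h$ on $c\,\cR_h$.
\end{lem}
\begin{proof}
The projection of $K_h$ along $V$ contains $(0,0)$, $(0,s(h))$ and a horizontal equilateral triangle of circumradius $r(h)$. Since $K_h\supset\frac12K_h+\frac12K_h''$, we get $|K_h|\ge c|\cR_h|$. Comparison with a quadratic polynomial on the John ellipsoid gives $|K_h|\le Ch^{n/2}$.

Let $p\in K_{h/2}$. Let $\zeta$ be a covector with $\zeta_a>0$ and $\langle\zeta,\cdot-p\rangle<h/2$ on $\cR_h$. The minimum of $\psi-\langle\zeta,\cdot-p\rangle$ on $K_h$ is at most $h/2$, so it is not attained on $\{\psi=h\}$. It is not attained on $\partial\cC$ either, since the $a$-derivative is negative there. Hence $\zeta\in\nabla\psi(K_h)$.

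Normalize the three factors of $\cR_h$ by John's lemma. Let $\delta$ be the least of the normalized distances from the components of $p$ to the boundaries of the first two factors and to the upper end of the third. The covectors $\zeta$ above fill a volume at least $ch^n/(\delta|\cR_h|)$, while $|\nabla\psi(K_h)|=2^n|K_h|$. Therefore
\[
h^n\le C\delta|\cR_h|^2\le C\delta h^n.
\]
Thus $|\cR_h|\asymp h^{n/2}$ and $\delta\ge c$. Taking $p=0$ gives the claim on $K_h''$. Letting $p$ vary gives $\cR_{h/2}\subset(1-c)\cR_h$.

Finally, take a convex combination of a highest point of $K_h$ and of a point over the triangle, with small fixed weights, and of a point of $K_h''$ chosen to adjust the $V$-component. This shows that over each $x$ in the projection of $c\,\cR_h$ there is a point of $K_h$ with $a\ge cs(h)$. Monotonicity in $a$ gives the last claim.
\end{proof}

\subsection{The sublevel sets are not round}
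\begin{lem}\label{lem:notround}
We have $\liminf_{h\to0}r(h)/s(h)=0$.
\end{lem}
\begin{proof}
Put $\ell_i=a-N_i(x)$, $d=\min_i\ell_i$ and $\mu=\partial_a\psi$. The linearized operator $\mathcal L=\psi^{jk}\partial_j\partial_k$ satisfies $\mathcal L\mu=\mathcal L\ell_i=0$, $\mathcal L\psi=n$ and $\mathcal L(\ell_i\mu)=2$. So for all constants $\sigma,\delta$ the function
\begin{equation}\label{eq:barrier}
\sigma\ell_i-\mu+\delta\Big(\psi-\frac n2\ell_i\mu\Big)
\end{equation}
is $\mathcal L$-harmonic. (Barriers of this type are familiar in the boundary theory of optimal transport, cf.\ \cite{Caf96}.) Fix a small $h_0$. For $\delta$ large and $\sigma$ larger, \eqref{eq:barrier} is non-negative on $\partial K_{h_0}$, because $\mu=0$ on $\partial\cC$. The maximum principle gives
\begin{equation}\label{eq:mubound}
0\le\mu\le Cd+C\psi\qquad\text{on }K_{h_0}.
\end{equation}
In particular $\psi(0,a)\le Ca^2$, so $s(h)\ge c\sqrt h$.

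Suppose that $r(h)\ge cs(h)$ for all small $h$. By Lemma~\ref{lem:psi}(4), $K''_h$ contains a ball of radius $c\sqrt h$. Since $|\cR_h|\asymp h^{n/2}$, all dimensions of $\cR_h$ are comparable to $\sqrt h$. Hence $\psi(p)\asymp|p|^2$ on $\cC$ near $0$. The limits of $\rho^{-2}\psi(\rho\,\cdot)$ as $\rho\to0$ then form a compact set $\mathcal B$, stable under taking further such limits. Each $\chi\in\mathcal B$ grows quadratically on $\cC$, is constant in $a$ below $\cC$, and has Monge--Amp\`ere measure $2^n\mathbf 1_\cC$.

The Legendre transform $\chi^*$ is finite on $\{\zeta_a\ge0\}$ and solves $\det D^2\chi^*=2^{-n}$ in the open half-space. Its contact sets are subdifferentials of $\chi$, hence compact. If one of them is not a point, its extreme points lie in $\{\zeta_a=0\}$, and so does the whole set. Thus $\chi^*$ is strictly convex and smooth in the open half-space. It follows that $\mu=\partial_a\chi$ is continuous, and that $\chi$ is smooth on the connected open set $\{\mu>0\}$. This set is dense in $\cC$, since its complement has no Monge--Amp\`ere mass.

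By \eqref{eq:mubound}, $\sigma(\chi)=\sup\mu/d$ is finite, the supremum being taken over the interior of $\cC$. It is positive and lower semicontinuous on $\mathcal B$. Choose $\chi$ minimizing it, and let $\sigma=\sigma(\chi)$. The function $\sigma\ell_i-\mu\ge\sigma(\ell_i-d)$ is not identically zero on $\{\mu>0\}$. By the strong maximum principle it is positive there, and therefore on all of $\cC\setminus\{\ell_i=0\}$. So for small $\delta$, the function \eqref{eq:barrier} formed with $\chi$ is positive on the compact set $\cC\cap\{\chi=1\}$. It stays positive there when $\sigma$ is replaced by a slightly smaller $\sigma'>0$, and it is non-negative on $\cC\cap\{\mu=0\}$. The maximum principle gives $\mu\le\sigma'd+\delta\chi$ on $\cC\cap\{\chi\le1\}$. A blow-up of $\chi$ then satisfies $\mu\le\sigma'd$, contradicting minimality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
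Let $\Lambda_h$ be a linear map normalizing the first two factors of $\cR_h$, and set $\psi_h(y,w)=h^{-1}\psi(\Lambda_h^{-1}y,s(h)w)$. By Lemma~\ref{lem:sections}, $\psi\le2^kh$ on $c(1-c)^{-k}\cR_h$, so the $\psi_h$ are locally uniformly bounded. Take a limit $\chi$ along a sequence with $r(h)/s(h)\to0$. The normalized cones converge to $\{w\ge0\}$. Thus $\chi$ is non-decreasing in $w$ and constant in $w$ for $w\le0$, and its Monge--Amp\`ere measure is a positive multiple of $\mathbf 1_{\{w>0\}}$. In particular $\{w=0\}$ carries no mass. Therefore $\chi(y,|w|)$ is an entire solution with constant right-hand side, hence a quadratic polynomial. It is non-negative, even in $w$ and zero at the origin. After a linear change of $y$ and a rescaling of $w$ we have $\chi=|y|^2+w_+^2$. The relation $h^n(\det\Lambda)^2=s^2$ then holds up to a factor tending to $1$, which we absorb in $h$.
\end{proof}

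\section{The Ricci-flat metric at the scale of the fibers}\label{sec:metric}
This section contains the proof of Theorem~\ref{thmB}.

\subsection{Notation and strategy}
\begin{defn}
A \emph{frame} consists of $\Lambda\in\GL_{n-1}(\R)$, numbers $s,h>0$ with $h^n(\det\Lambda)^2=s^2$, and affine functions $\ell,q$ of $x$. It defines
\[
y=\Lambda x,\qquad\alpha=\frac{a-\ell(x)}{s},\qquad\beta=\frac{b+\ell(x)}{s},\qquad w=\alpha_+-\beta_+,\qquad\Phi=\frac{\varphi-q(x)}{h}.
\]
We require that the inequalities $|y|,\alpha,\beta\le1$ imply those defining $U_t$. Put $D_\rho=\{|y|,\alpha,\beta<\rho\}\subset U_t$. The \emph{error} of the frame is
\[
\eps=\sup_{D_1}|\Phi-\Phi_0|,\qquad\text{where }\Phi_0=|y|^2+\max\{\alpha,\beta,0\}^2.
\]
Let $r$ be the maximum of $|x'|$ on the ellipsoid $\{|y|\le1\}$, and let $r_-\le r$ be its smallest semi-axis. The \emph{coupling} is $\lambda=r/s$. The frame is \emph{large} if $r_-\ge\log s\ge1$.
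\end{defn}

From now on the two charts are the holomorphic coordinates with real parts $(y,\alpha)$ and $(y,-\beta)$. In both, $\MA(\Phi)=2^n|f_t|^2$. For a large frame we have $\lambda\ge1/s\ge1/T$. So along large frames with $\lambda\to0$, the numbers $s,r_-,T$ tend to infinity, and $f_t-1=o(\lambda)$. By \eqref{eq:trop},
\begin{equation}\label{eq:sum}
\alpha+\beta\le C\lambda\qquad\text{on }D_1.
\end{equation}

Let $G_0=|y|^2+w^2$. Let $G(y,w)$ be smooth and $C^2$-close to $G_0$ on the cylinder $\{|y|\le\frac12,\ |w|\le\frac34\}$, and let $w^*(y)$ minimize $G(y,\cdot)$. We transplant $G$ to $\overline D_{1/2}$ by
\[
\widehat G(y,\alpha,\beta)=\max\big\{G(y,\max\{\alpha,w^*\}),\ G(y,\min\{-\beta,w^*\})\big\}.
\]
Then $\widehat G_0=\Phi_0$. For a fixed smooth function $g$ and $\lambda\le\eta\to0$, we have
\begin{equation}\label{eq:hat}
\widehat{G_0+\eta g}=\Phi_0+\eta g(y,w)+O(\eta^2).
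\end{equation}
Indeed $w^*=O(\eta)$. By \eqref{eq:sum} the formula is exact where $\max\{\alpha,\beta\}\ge C\eta$, and elsewhere both sides equal $|y|^2+\eta g(y,0)+O(\eta^2)$.

We proceed in three steps.
\begin{itemize}
\itemsep0pt
\item (Section~\ref{sec:comp}) The functions $\widehat G$ serve as barriers for $\Phi$, up to an error $O(\lambda)$.
\item (Section~\ref{sec:improve}) A frame can be replaced by a smaller one, with error at most $\eps/2+O(\lambda)$.
\item (Section~\ref{sec:drift}) Along this iteration $\lambda$ decreases and $r/r_-$ stays bounded.
\end{itemize}

\subsection{A comparison principle}\label{sec:comp}
\begin{lem}\label{lem:comp}
Consider a large frame with $\eps+\lambda$ small, and let $G$ be as above.
\begin{enumerate}
\itemsep0pt
\item If $\det D^2G\le2^n-\lambda$, then $\sup_{D_{1/2}}(\Phi-\widehat G)\le\max_{\partial D_{1/2}}(\Phi-\widehat G)+C\lambda$.
\item If $\det D^2G\ge2^n+\lambda$, then $\inf_{D_{1/2}}(\Phi-\widehat G)\ge\min_{\partial D_{1/2}}(\Phi-\widehat G)-C\lambda$.
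\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $M$ be the boundary maximum, which is small in absolute value. Consider $\Phi-G(y,\alpha)$ on the compact subset $\overline D_{1/2}\cap\{\alpha\ge-\frac34\}$ of the $u$-chart. It has no interior maximum, since $\MA(\Phi)>\det D^2G$. On $\partial D_{1/2}$ we have $\widehat G\le G(y,\alpha)+C\lambda$ by \eqref{eq:sum}. On $\{\alpha=-\frac34\}$ we have $\Phi\le|y|^2+\frac14+\eps<G(y,\alpha)+M$. Hence
\[
\Phi\le G(y,\alpha)+M+C\lambda\qquad\text{where }\alpha\ge-\tfrac34,
\]
and likewise with $-\beta$ in place of $\alpha$, where $\beta\ge-\frac34$. This proves the claim where $\alpha\ge w^*$ or $-\beta\le w^*$. Any other point lies in the compact part $\{\alpha\le w^*\le-\beta\}$ of a conic $\{z=\mathrm{const}\}$. There $\widehat G$ is constant and $\Phi$ is subharmonic, so the maximum principle concludes.

(2) Let $\delta=C'\lambda$, with $C'$ a large constant, and put
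\[
\Phi_-=\widehat G(y,\alpha+\delta,\beta+\delta)+\lambda(e^\alpha+e^\beta).
\]
Then $|\Phi_--\widehat G|\le C\lambda$. It suffices to show that $\Phi-\Phi_-$ has no interior minimum. Suppose it has one at $p$.

First, $uv\ne0$ at $p$. Indeed, $du\neq0$ along $\{u=0\}$, and $e^\alpha$ is a smooth positive multiple of $|u|^{1/s}$. Along a curve leaving $\{u=0\}$ transversally, $e^\alpha$ increases faster than linearly. The function $\Phi$ and the first term of $\Phi_-$ are locally Lipschitz, and $e^\beta$ decreases at most linearly. The same applies to $v$.

Suppose that $\alpha+\delta>w^*$ or $-\beta-\delta<w^*$ at $p$. Then $\Phi_-$ is touched from below at $p$ by the sum of a smooth plurisubharmonic function and one of $G(y,\alpha+\delta)$, $G(y,-\beta-\delta)$. So $\MA(\Phi)\ge2^n+\lambda$ at $p$, which is false.

In the remaining case $\alpha+\beta\le-2\delta$ at $p$, and $\Phi_-$ is touched from below by $G(y,w^*(y))+\lambda(e^\alpha+e^\beta)$. The first term is uniformly convex in $y$, and $\alpha+\beta$ depends only on $z$. The Cauchy--Binet formula gives
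\[
\MA(\Phi)\ge c\lambda^2e^{\alpha+\beta}\,|\partial(\alpha+\beta)|^2\qquad\text{at }p.
\]
Now $|P_t|\le e^{s(\alpha+\beta)+Cr}\le e^{-(2C'-C)r}$ at $p$. For $C'$ large, \eqref{eq:smooth} and $r_-\ge1$ yield $|\partial(\alpha+\beta)|\ge cs^{-1}e^{-s(\alpha+\beta)-Cr}$. Using $\lambda\ge1/s$ and $s\le e^r$, we find
\[
\MA(\Phi)\ge cs^{-4}e^{-(2s-1)(\alpha+\beta)-Cr}\ge c\,e^{(2C'-C-4)r}>2^{n+1}.
\]
This is again a contradiction.
\end{proof}

\subsection{Passing to a smaller frame}\label{sec:improve}
We first identify the linearized equation. Let $\mathcal U=\{|y|<1,\ |w|<1\}\subset\R^n$.

\begin{lem}\label{lem:linear}
Consider a sequence of large frames with $\eps+\lambda\le\eta\to0$. Along a subsequence, $N(\Lambda^{-1}y)/(s\eta)$ converges to a convex homogeneous function with $0\le N_\infty(y)\le C|y|$. Moreover there is a function $f$ on $\mathcal U$ with $|f|\le1$ and
\begin{equation}\label{eq:linear}
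\Delta f=-4N_\infty(y)\,\delta_{\{w=0\}},
\end{equation}
such that $\eta^{-1}(\Phi-\Phi_0)-f(y,w)\to0$ uniformly over compact subsets of $\mathcal U\setminus\{w=0\}$.
\end{lem}
\begin{proof}
The first claim follows from $N(\Lambda^{-1}y)\le Cr|y|$. We may assume that $\Lambda Y$ converges to a union $Y_\infty$ of hyperplanes. Since $r_-\to\infty$ and $1/s=o(\eta)$, \eqref{eq:trop} gives
\[
\eta^{-1}(\alpha+\beta)\to2N_\infty(y)\qquad\text{locally uniformly for }y\notin Y_\infty.
\]
Work on the universal cover of the $u$-chart, with $(y,\alpha)$ in a compact subset of $\mathcal U\cap(\{w>0\}\cup\{y\notin Y_\infty\})$. There $|\Phi-G_0(y,\alpha)|\le C\eta$. By Theorem~\ref{thm:savin}, a subsequence of $\eta^{-1}(\Phi-G_0(y,\alpha))$ converges smoothly to a harmonic function $f_+$. The deck group is a lattice of imaginary translations, generated by vectors of length $O(1/r_-+1/s)$. So $f_+$ depends only on the real parts. In the same way the $v$-chart gives a harmonic function $f_-$ on $\mathcal U\cap(\{w<0\}\cup\{y\notin Y_\infty\})$. For $y\notin Y_\infty$,
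\[
f_--f_+=\lim\eta^{-1}(\alpha^2-\beta^2)=4wN_\infty(y).
\]
Set $f=f_\pm$ on $\{\pm w>0\}$. Then $|f|\le1$, and \eqref{eq:linear} holds outside $Y_\infty\times\{0\}$. This set is a finite union of linear subspaces of codimension two, so it is removable for bounded solutions.
\end{proof}

A quadratic polynomial $G$ close to $G_0$, with $\det D^2G=2^n$, can be written as
\[
G=q_1(y)+|Ay|^2+(\det A)^{-2}(w-\ell_1(y))^2,
\]
with $q_1,\ell_1$ affine and $A$ close to the identity. For $0<\theta<\frac18$, it defines a new frame by
\begin{equation}\label{eq:new}
\tilde y=\frac{Ay}{\theta},\qquad\tilde\alpha=\frac{\alpha-\ell_1}{\theta\det A},\qquad\tilde\beta=\frac{\beta+\ell_1}{\theta\det A},\qquad\tilde\Phi=\frac{\Phi-q_1}{\theta^2}.
\end{equation}
We have $\tilde s=\theta s\det A$ and $\tilde\Phi-\tilde\Phi_0=\theta^{-2}(\Phi-\widehat G)$.

\begin{lem}\label{lem:improve}
There are constants $\theta$ and $C_0$ with the following property. For every large frame with $\eps+\lambda$ small enough, there is such a polynomial $G=G_0+O(\eps+\lambda)$ for which the new frame has error $\tilde\eps\le\eps/2+C_0\lambda$.
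\end{lem}
\begin{proof}
Fix $\theta$, to be chosen below. The choice $G=G_0$ gives $\tilde\eps\le\theta^{-2}\eps$. So if the lemma fails for every $C_0$, it fails along a sequence with $\eps\to0$ and $\lambda/\eps\to0$. Apply Lemma~\ref{lem:linear} with $\eta=\eps+\lambda$. Then $N_\infty=0$ and $f$ is harmonic.

We claim that the convergence to $f$ is uniform on $D_{1/4}$. Given $\tau>0$, choose a smooth function $g\ge0$ on $\{|y|\le\frac12\}\times\R$ such that $\Delta g<0$, $g\ge3$ near $\{|y|=\frac12,\ w=0\}$, and $g\le\tau$ for $|y|\le\frac14$. For instance, take the bounded harmonic function whose boundary value is a narrow bump in $w$, and add a small multiple of $1-|y|^2$. Put $G_\pm=G_0+\eta(f\pm g)$. Then
\[
\det D^2G_+\le2^n-c\eta,\qquad\det D^2G_-\ge2^n+c\eta.
\]
By \eqref{eq:hat} and Lemma~\ref{lem:linear}, we have $\widehat G_--o(\eta)\le\Phi\le\widehat G_++o(\eta)$ on $\partial D_{1/2}$. Lemma~\ref{lem:comp} extends these inequalities to $D_{1/2}$. As $\tau$ is arbitrary, the claim follows.

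Let $f_2$ be the Taylor polynomial of order two of $f$ at $0$. It is harmonic and has bounded coefficients. Take $G=G_0+\eta f_2+O(\eta^2)w^2$, with the last term chosen so that $\det D^2G=2^n$. The new domain $\tilde D_1$ lies in $D_{2\theta}$. Hence $\tilde\eps\le\theta^{-2}\eta(C\theta^3+o(1))$, with $C$ depending only on $n$. For $\theta$ small this is at most $\eps/2$, a contradiction.
\end{proof}

We call the new frame a \emph{successor}. Passing to it multiplies each of $r,r_-,s$ by $\theta(1+O(\eps+\lambda))$. In particular, when $\lambda$ is small, the inequality $\eps\le8C_0\lambda$ is inherited by the successor.

\subsection{The drift of the frames}\label{sec:drift}
Changes of size $O(\lambda)$ could accumulate over many scales. We now show that they accumulate in the right direction.

\begin{lem}\label{lem:drift}
There are constants $k$ and $e_0$ with the following property. Consider a frame with $\eps\le8C_0\lambda$ and $\lambda$ small enough. Pass $k$ times to a successor, assuming that each frame to which this is applied is large. Then each of the quantities
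\[
\frac rs,\qquad r|\Lambda x|,\qquad\frac1{s|\Lambda x|}\qquad(0\ne x\in V)
\]
is multiplied by at most $1-\lambda$. The same holds for $r/r_-$, provided that $r/r_-\ge e_0$.
\end{lem}
\begin{proof}
In this proof $c$, $C$ and $O(1)$ do not depend on $k$. Fix $k$, and consider a sequence of counterexamples with $\lambda\to0$. For the last assertion we may also assume that $r/r_-\to\infty$. Apply Lemma~\ref{lem:linear} with $\eta=(8C_0+1)\lambda$.

The $k$ steps compose to a single change \eqref{eq:new}, with $\theta$ replaced by $\rho=\theta^k$. Let $G$ be its polynomial. A subsequence of $(G-G_0)/\eta$ converges to a harmonic quadratic polynomial $f_*$, and
\[
A^TA=I+\eta H+o(\eta),\qquad H=\tfrac12D_y^2f_*.
\]
The last frame has error at most $\eta$. Hence $|f-f_*|\le\rho^2$ on $\rho\,\mathcal U\setminus\{w=0\}$. The interior estimate for harmonic functions gives $2H=D^2_yf(0,\rho/2)+O(1)$.

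The Hessian $D^2N_\infty$ is a measure with values in positive semi-definite matrices. By homogeneity, its mass on $\{|y|<\tau\}$ is $\tau^{n-2}B$ for a matrix $B\ge0$. Differentiating \eqref{eq:linear} twice in $y$ and using the Newtonian kernel, we get
\[
D_y^2f(0,\rho/2)=c_n\int_{|y|<1/2}\frac{D^2N_\infty(dy)}{(|y|^2+\rho^2/4)^{(n-2)/2}}+O(1)=c_n'\log(1/\rho)\,B+O(1),
\]
with $c_n,c_n'>0$. Therefore
\begin{equation}\label{eq:drift}
H=c\,k\,B+O(1).
\end{equation}

We have $r=\max|\Lambda^{-T}e|$, over unit vectors $e\in V^\perp$. Let $e$ realize this maximum for the last frame, and let $\hat y$ be a limit of the unit vectors in the direction of $\Lambda^{-T}e$. Then $|\Lambda^{-T}e|=(1+o(1))r$, and $N(x)\ge c|\langle e,x\rangle|$. Hence $N_\infty(y)\ge c|\langle\hat y,y\rangle|$. Since also $N_\infty\le C|y|$, the slope of $N_\infty$ increases by a definite amount along every line parallel to $\hat y$ passing near $0$. So $B(\hat y,\hat y)\ge c$. By \eqref{eq:drift}, the last frame satisfies
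\[
\tilde r=\rho|A^{-T}\Lambda^{-T}e|\le\rho r\,\big(1-(ck-C)\eta\big),\qquad\tilde s=\rho s\det A\ge\rho s\,\big(1+(ck-C)\eta\big).
\]

Next, take any sequence of non-zero vectors $x\in V$. The function $N_\infty$ is constant along the limiting direction of $\Lambda x$, so $B$ vanishes in that direction. By \eqref{eq:drift}, the ratio $|A\Lambda x|/|\Lambda x|$ lies between $1-C\eta$ and $1+C\eta$.

Finally, suppose that $r/r_-\to\infty$, and let $x$ be a unit vector maximizing $|A\Lambda x|$. The derivative of $N(\Lambda^{-1}y)/(s\eta)$ in the unit direction of $\Lambda x$ is $O(r_-/r)$. So $B$ vanishes in the limiting direction again, and $\tilde r_-\ge\rho r_-(1-C\eta)$.

For $k$ large, these estimates give all the asserted inequalities, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Fix data $(\Lambda,s,h)$ from Proposition~\ref{prop:start}, for a sufficiently small $\eps$. Take as initial frame $(\Lambda/T,sT,hT^2)$, with $\ell=q=0$. For small $t$ it is large, and by Lemma~\ref{lem:psi} its error is at most $2\eps$. Its coupling is at most $\eps$. The quantities in Lemma~\ref{lem:drift} do not depend on $t$ for this frame. We pass to successors until we reach a frame that is not large, and index the frames by $j$.

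As long as $\eps_j>8C_0\lambda_j$, we have $\eps_{j+1}\le\frac58\eps_j$, and the coupling changes by a total factor $1+O(\eps)$. So after a number of steps bounded independently of $t$ we have $\eps_j\le8C_0\lambda_j$. From then on this inequality persists and Lemma~\ref{lem:drift} applies. The number $1/\lambda_j$ changes by $O(1)$ at each step, and increases by at least $1$ every $k$ steps. Thus the smallness assumptions remain valid, and
\[
\lambda_j\asymp\frac1{j+1},\qquad r/r_-\le C.
\]

At each step $r_-$ is multiplied by a factor between $\theta/2$ and $2\theta$. So the process stops after a number of steps comparable to $\log T$. The last frame satisfies $r\asymp r_-\asymp\log s$ and $s=r/\lambda$. Hence
\[
\lambda\asymp\frac1{\log T},\qquad r\asymp\log\log T,\qquad r^2\eps\to0.
\]
Since $\sum_j\lambda_j\to\infty$, Lemma~\ref{lem:drift} also gives
\begin{equation}\label{eq:passive}
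r|\Lambda x|\to0\quad\text{and}\quad s|\Lambda x|\to\infty,\qquad\text{uniformly for unit vectors }x\in V.
\end{equation}
Put $\Phi_t=r^2\Phi$ and $E_t=s/r\asymp\log T$. On $D_1$ we have
\[
\Phi_t=r^2|\Lambda x|^2+E_t^{-2}\max\{a-\ell,\ b+\ell,\ 0\}^2+o(1).
\]
As $r\to\infty$, the domain $D_1$ eventually contains any given sublevel set of this model.

It remains to simplify the coordinates. Complete the square:
\[
r^2|\Lambda x|^2=Q_t(x_1,x_2)+|M_t(\hat x-l_t(x_1,x_2))|^2,
\]
with $l_t$ linear. The forms $Q_t$ are uniformly positive and bounded because $r/r_-\le C$, and $M_t\to0$ by \eqref{eq:passive}. Multiplying $z_3,\dots,z_{n-1}$ by monomials in $z_1,z_2$, we may assume that $l_t$ is bounded. It can then be dropped, at the cost of $o(1)$. Next replace $(u,v)$ by $(cz^mu,\,c^{-1}z^{-m}v)$, with $c>0$ and $m\in\Z^{n-1}$ chosen so that $a-\ell=\log|u|+O(|x|)$. Then also $b+\ell=\log|v|+O(|x|)$. On a sublevel set of the model, $|x|=o(E_t)$ by \eqref{eq:passive}. These monomial changes preserve the logarithmic volume form and the form of the equation. This proves Theorem~\ref{thmB}. \qed

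\section{Special Lagrangians over the amoeba}\label{sec:slag}
We now prove Theorems~\ref{thmA} and~\ref{thmC}. We use compactness of integral currents, the monotonicity formula and Allard's regularity theorem, for which see \cite{Sim}.

\subsection{Setting and plan of the proof}
We work along a sequence $t\to0$ with $Q_t\to Q$, and use the metric $dd^c\Phi_t$, where $d^c=\frac i2(\bar\partial-\partial)$. Write $w=(w_0,\hat w)\in\R^{n-2}$, and let
\[
W=\big((\C^*)^2\times\R^{n-2}\big)\setminus\big(S\times\{w_0=0\}\big).
\]
Over a compact subset of $W$ on which $w_0>0$ or $P\ne0$, we use the local coordinates
\[
\log z_1,\quad\log z_2,\quad E_t^{-1}\log u,\quad M_t(\log z_3,\dots,\log z_{n-1}).
\]
The last $n-2$ of them have real part $w+o(1)$. Their imaginary part $\vartheta\in\R^{n-2}$ is defined modulo a lattice $\Theta_t$ that becomes dense. Where $w_0<0$ we use $-\log v$ instead of $\log u$. By Theorems~\ref{thmB} and~\ref{thm:savin}, $\Phi_t$ converges smoothly to $Q(x_1,x_2)+|w|^2$ in these coordinates.

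The potential $Q$ defines a flat K\"ahler form $\omega$ on $(\C^*)^2$. Let $x_j+i\theta_j$ now denote real linear combinations of $\log z_1,\log z_2$ for which $Q=x_1^2+x_2^2$. Let $J$ be the complex structure with holomorphic coordinates $\theta_1+i\theta_2$ and $x_1-ix_2$. The $J$-holomorphic curves are the surfaces calibrated by $d\theta_1\wedge d\theta_2-dx_1\wedge dx_2$, and $\omega$ vanishes on them. The compact irreducible ones are the tori $\TT_x=\Log^{-1}(x)$, which all have the same area $\mathfrak a$. The calibration vanishes on $S$, so $S$ is totally real for $J$.

Both theorems follow from the next statement.

\begin{prop}\label{prop:cross}
Let $z\in(\C^*)^2\setminus S$, $x=\Log z$ and $\hat w\in\R^{n-3}$. Let $c_t:[0,1]\to U_t$ be paths such that $\pi_t\circ c_t$ stays within $o(1)$ of the segment $\{z\}\times[-1,1]\times\{\hat w\}$, and goes from $w_0=1+o(1)$ to $w_0=-1+o(1)$. Let $L_t^\tau$, $\tau\in[0,1]$, be weakly continuous families of special Lagrangian cycles with $c_t(\tau)\in L_t^\tau$. Then, for $t$ small:
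\begin{enumerate}
\itemsep0pt
\item if $x\notin\cA$, every $L_t^\tau$ is a smooth torus;
\item if $x\in\cA$ is a regular value of $\Log|_S$, some $L_t^\tau$ is not smooth.
\end{enumerate}
\end{prop}

We have no smooth control of the metric near $S\times\{w_0=0\}$, and limits of special Lagrangians may have boundary there. In Section~\ref{sec:limits} we describe these limits. In Section~\ref{sec:holes} we show that a boundary is detected by a period of $d^cQ$, computed away from $S$. In Section~\ref{sec:cross} we check that this period vanishes along a smooth family.

\subsection{Limits of special Lagrangian cycles}\label{sec:limits}
We have $\int_\gamma\Omega_t=\pm(2\pi i)^n(1+o(1))$. The form $\Omega_t$ has constant norm, which can be computed in the coordinates above. It follows that every special Lagrangian cycle $L$ has volume $(1+o(1))\,\mathfrak a\operatorname{covol}(\Theta_t)$. Let $\nu(L)$ be the image under $\pi_t$ of the volume measure of $L$, divided by $\operatorname{covol}(\Theta_t)$. Here we first multiply by a fixed cut-off function supported in $U_t$ and equal to $1$ on $\{\cH_t\le R_t\}$, for some $R_t\to\infty$. Then $\nu(L)$ depends continuously on $L$.

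\begin{lem}\label{lem:limit}
Let $L_t$ be special Lagrangian cycles. Along a subsequence, $\nu(L_t)$ converges on $W$ to the area measure of a locally finite sum $\Sigma$ of $J$-holomorphic curves, each contained in a level set of $w$. The total area of $\Sigma$ is at most $\mathfrak a$, and its support contains every limit point of $\pi_t(L_t\cap U_t)$ in $W$. Where $\Sigma$ is smooth of multiplicity one, the lifts of $L_t$ converge smoothly, with one sheet, to $\Sigma\times\R^{n-2}_\vartheta$.
\end{lem}
\begin{proof}
Over a small ball of $W$, lift $L_t$ to the cover on which $\vartheta$ is single-valued. The lifts are $\Theta_t$-invariant calibrated cycles, with locally bounded mass by the volume formula. A subsequence converges to a special Lagrangian integral cycle of the flat metric. The masses converge as well, since the currents are calibrated. The limit is invariant under all translations in $\vartheta$, so it is of the form $\Sigma\times\R^{n-2}$.

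A Lagrangian plane containing the $\vartheta$-directions is annihilated by $dw$. The phase is fixed by the period $\int_\gamma\Omega_t$. So, up to orientation, $\Sigma$ is calibrated by $d\theta_1\wedge d\theta_2-dx_1\wedge dx_2$. View it as a current in the complex manifold $((\C^*)^2,J)\times\C^{n-2}$, where it is closed, positive and rectifiable. By King's theorem \cite{Kin} it is a holomorphic chain, and the real-valued map $w$ is constant on each component. The last two assertions follow from the monotonicity formula and from Allard's theorem.
\end{proof}

\begin{lem}\label{lem:side}
Suppose that $L_t$ passes through points whose images under $\pi_t$ converge to $(z,w)$, with $w_0>0$. Then $\Sigma=\TT_{\Log z}\times\{w\}$. For small $t$, the cycle $L_t$ is a smooth torus in $U_t\cap\{u\ne0\}$, which is a graph over the angles $(\arg z_1,\dots,\arg z_{n-1},\arg u)$. If $w_0<0$, the same holds with $v$ in place of $u$.
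\end{lem}
\begin{proof}
The whole level $(\C^*)^2\times\{w\}$ lies in $W$. A component of $\Sigma$ through $(z,w)$ is therefore a closed curve of finite area in a complete flat manifold with positive injectivity radius. By monotonicity it is compact, so it is $\TT_{\Log z}$. It has area $\mathfrak a$, and hence is all of $\Sigma$. By Lemma~\ref{lem:limit}, $L_t$ is a graph near this torus. There is nothing else, as the support of $L_t$ is connected.
\end{proof}

\subsection{Holomorphic curves with boundary on $S$}\label{sec:holes}
Fix a torus $\TT=\TT_x$ meeting $S$ transversally, in a finite and possibly empty set. Near each $p\in\TT\cap S$, choose $J$-holomorphic coordinates $(\zeta_1,\zeta_2)$ centered at $p$ in which $S=\R^2$. This is possible because $S$ is real analytic and totally real. After a real linear change, $\TT$ is given by $\zeta_2=i\zeta_1+O(\zeta_1^2)$. Fix a small $\rho$, the bidisc $\Delta_p=\{|\zeta_1|\le\rho,\ |\zeta_2|\le2\rho\}$, and the loop $m_p=\TT\cap\Delta_p\cap\{|\zeta_1|=3\rho/4\}$. Let $\TT^\circ$ be the complement in $\TT$ of the discs $\{|\zeta_1|<\rho/4\}$.

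Let $O=((\C^*)^2\setminus S)\times\R^{n-2}$. Choose a distance inducing weak convergence on the measures of mass at most $2\mathfrak a$ on $O$. Write $\mathbf d(\nu)$ for the distance from $\nu$ to the area measure of $\TT\times\{0\}$. Let $\Sigma$ be a sum of $J$-holomorphic curves in level sets of $w$, closed in $O$ and of area at most $\mathfrak a$. If $\mathbf d(\Sigma)$ is small, Allard's theorem shows that near $\TT^\circ\times\{0\}$ it is a single smooth graph. The loops $m_p$ lift to this graph.

\begin{lem}\label{lem:holes}
Suppose that $\mathbf d(\Sigma)$ is small enough, and that $d^cQ$ has zero integral on the lift of every $m_p$. Then $\Sigma$ is the restriction to $O$ of a torus $\TT_{\tilde x}\times\{\tilde w\}$.
\end{lem}
\begin{proof}
Let $\Sigma_0\subset(\C^*)^2\setminus S$ be the part of $\Sigma$ in the level of $w$ containing the graph. It suffices to show that the closure of $\Sigma_0$ in each $\Delta_p$ is a holomorphic disc. Indeed, the graph then closes up to a compact curve, which uses all the available area.

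\emph{Step 1: as $\mathbf d(\Sigma)\to0$, all limit points of $\Sigma_0\cap\Delta_p$ lie in $\TT$.} Away from $S$ this follows from monotonicity. Suppose that points $\zeta^*\in\Sigma_0$ tend to a point of $S\setminus\TT$. Take a small ball around that point, disjoint from $\TT$. The function
\[
|\operatorname{Im}\zeta|^2-\tfrac12|\operatorname{Re}(\zeta-\zeta^*)|^2
\]
is strictly plurisubharmonic, positive at $\zeta^*$ and non-positive on $S$. It is negative where $\Sigma_0$ meets the boundary of the ball, since $\Sigma_0$ is close to $S$ there. So it has an interior maximum on $\Sigma_0$, which is impossible.

\emph{Step 2: reflection.} By Step 1, $\Sigma_0\cap\Delta_p$ avoids $\{|\zeta_2|=2\rho\}$, and so has no vertical component. Over $\rho/2\le|\zeta_1|\le\rho$ it is a single graph $\zeta_2=f(\zeta_1)$, with $|f-i\zeta_1|\le|\zeta_1|/2$. The projection to $\zeta_1$ is proper over the non-real points of the disc, and it has degree one. So $f$ extends to a bounded holomorphic function on the two open half-discs.

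Suppose that $f$ has a non-real cluster value at a real point $\tau$. This gives a point of $\Sigma_0$ over $\tau$, near which the projection is a branched cover, necessarily of degree one. So $f$ extends holomorphically across $\tau$, with $\operatorname{Im}f(\tau)\ne0$. The remaining real points form a compact set $I$, at which $\operatorname{Im}f\to0$. Put
\[
f^*(\zeta_1)=\overline{f(\bar\zeta_1)},\qquad g=\frac{f+f^*}2,\qquad h=\frac{f-f^*}{2i}.
\]
At real points outside $I$, both $g$ and $h$ are real and $h\ne0$. At points of $I$ we have $\operatorname{Im}g\to0$ and $\operatorname{Re}h\to0$. By the Schwarz reflection principle, $g$ and $h^2$ extend holomorphically to the whole disc. On the real axis, $h^2>0$ outside $I$ and $h^2\le0$ on $I$. Near the boundary circle $|h-\zeta_1|\le|\zeta_1|/2$, so $h^2$ has exactly two zeros, counted with multiplicity. Each component of $I$ accounts for at least two zeros. Hence $I$ is empty, a point or an interval.

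\emph{Step 3: $I$ is not an interval.} Otherwise $h^2$ has simple zeros at the endpoints, and $h$ has opposite boundary values on the two sides of $I$. The graph of $f=g+ih$ then has as inner boundary the Jordan curve
\[
\big\{\big(\tau,\ g(\tau)\pm\sqrt{-h^2(\tau)}\big):\tau\in I\big\}\subset S.
\]
The form $\omega=dd^cQ$ vanishes on the graph. By Stokes' theorem, the integral of $d^cQ$ on the lift of $m_p$ equals, up to sign, the integral of $\omega$ over the region of $S$ enclosed by this curve. It is non-zero, because $S$ is a complex curve for the standard complex structure. This contradicts the assumption.

So $I$ has at most one point, and the bounded function $f$ extends over the disc.
\end{proof}

\subsection{Crossing the amoeba}\label{sec:cross}
\begin{proof}[Proof of Proposition~\ref{prop:cross}]
We treat both cases together, with $\TT=\TT_x$. In case (2) we assume for contradiction that, along a subsequence, all the $L_t^\tau$ are smooth. By Allard's theorem they then form an isotopy.

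Let $\nu_t^\tau$ be $\nu(L_t^\tau)$ translated by $-w(c_t(\tau))$. The function $\tau\mapsto\mathbf d(\nu_t^\tau)$ is continuous, and $\mathbf d(\nu_t^0)\to0$ by Lemma~\ref{lem:side}. Fix a small $\eta>0$. Let $\tau_t$ be the first time at which this function equals $\eta$, or $\tau_t=1$ if there is none. By Lemma~\ref{lem:limit}, for $t$ small and all $\tau\le\tau_t$, the part of $L_t^\tau$ near $\TT^\circ\times\{w(c_t(\tau))\}$ is a single smooth graph over $\TT^\circ\times(\R^{n-2}/\Theta_t)$.

For $p\in\TT\cap S$, let $m_p^\tau$ be the lift of $m_p$ to this graph along which
\[
\arg u=\arg z_3=\dots=\arg z_{n-1}=0.
\]
It varies continuously with $\tau$. By Lemma~\ref{lem:side}, $m_p^0$ bounds a disc in $L_t^0\subset U_t$. We can deform this disc continuously in two ways: as a disc in $L^\tau_t$, and as a disc in $U_t$, both with boundary $m_p^\tau$. The two discs form a null-homologous sphere in $X_t$, and the first has zero symplectic area. Therefore, for $\tau\le\tau_t$,
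\begin{equation}\label{eq:loop}
m_p^\tau\text{ is contractible in }L_t^\tau,\qquad\text{and}\qquad\int_{m_p^\tau}d^c\Phi_t=0.
\end{equation}

Suppose that $\mathbf d(\nu_t^{\tau_t})=\eta$ along a subsequence. Let $\Sigma$ be a limit of these measures on $O$, so that $\mathbf d(\Sigma)=\eta$. Since $\vartheta$ is constant on the loops, the integrals in \eqref{eq:loop} converge to the periods of $d^cQ$ on $\Sigma$. By Lemma~\ref{lem:holes}, $\Sigma$ is a flat torus. It contains $(z,0)$ by Lemma~\ref{lem:limit}, so it is $\TT\times\{0\}$. This contradicts $\mathbf d(\Sigma)=\eta$. Hence $\tau_t=1$ for $t$ small.

In case (1) we have $\TT^\circ=\TT$, so every $L_t^\tau$ is a graph over a torus, as claimed.

In case (2), pick $p\in\TT\cap S$. By transversality, $P$ has winding number $\pm1$ along $m_p$. So does $P_t$ along $m_p^1$. As $\arg u$ is constant on this loop, $v=P_t/u$ has winding number $\pm1$ along it. But $v$ is defined and nowhere zero on $L_t^1$ by Lemma~\ref{lem:side}, and $m^1_p$ is contractible in $L_t^1$ by \eqref{eq:loop}. This is the desired contradiction.
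\end{proof}

The critical points of $\Log|_S$ are those where the logarithmic Gauss map $[z_1\partial_1P:z_2\partial_2P]$ is real. This holomorphic map is non-constant, because $S$ is irreducible and has a two-dimensional Newton polygon. So regular points are dense in $S$. By Sard's theorem, the regular values lying in $\cA$ are dense in $\cA$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that there are such sets $\mathcal Z\subset X_t$ with $\dim \mathcal Z\le2n-2$, for a sequence $t\to0$. Choose a regular value $x\in\cA$ and a point $(z_1,z_2)\in\TT_x\setminus S$. Consider the arc in $U_t$ over this point given by $z_3=\dots=z_{n-1}=1$ and $u\in[e^{-E_t},e^{E_t}]$. A closed subset of dimension at most $2n-2$ in a connected $2n$-manifold has dense and connected complement \cite[Chapter IV]{HW}. So an arbitrarily small connected neighbourhood of the arc contains a path which avoids $\mathcal Z$ and joins points close to the two ends. The fibers through this path are all smooth, contradicting Proposition~\ref{prop:cross}(2).

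For the second statement, take $\mathcal Z=\rho^{-1}(\Gamma)$. Hurewicz's theorem on closed maps \cite[Theorem VI.7]{HW} gives $2n-1\le\dim \mathcal Z\le\dim\Gamma+n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Suppose that points of $\pi_t(\mathcal Z_t)$ converge to $(z,w)$. Lemma~\ref{lem:side} gives $w_0=0$. Proposition~\ref{prop:cross}(1), applied to the arcs through these points along which only $|u|$ and $|v|$ vary, gives $\Log z\in\cA$.

Conversely, let $z\notin S$ be such that $\Log z\in\cA$ is a regular value, and let $\hat w$ be arbitrary. By Proposition~\ref{prop:cross}(2), an arc over $\{z\}\times[-1,1]\times\{\hat w\}$ meets $\mathcal Z_t$ for $t$ small. By Lemma~\ref{lem:side}, it does so at points with $w_0\to0$. Such $z$ are dense in $\Log^{-1}(\cA)$, which concludes the proof.
\end{proof}

\subsection{Comparison with earlier work}
\begin{enumerate}
\item The change from the $u$-chart to the $v$-chart in Proposition~\ref{prop:cross} is the topological transition found by Joyce \cite{Joy} in his $U(1)$-invariant fibrations, where it takes place through a Harvey--Lawson cone. We show that the transition is forced for the Ricci-flat metric, without any symmetry of the metric or of the fibers. We do not identify the singularities of the fibers.

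\item There is no conflict with the discriminants of codimension two in \cite{KS,NXY,MPS,AHJMM}. They are defined in the coordinates $\xi=T^{-1}\log|Z|$, in which the amoeba $T^{-1}\cA$ shrinks to a tropical curve. For $n=3$ this curve consists of the three edges, in the graph of \cite{MPS}, that meet at $\xi^\circ$. So the non-archimedean fibration has the right discriminant in the limit, but no special Lagrangian fibration of class $\gamma$ realizes it for small $t\ne0$. For $n=2$ the amoeba is a finite set, in agreement with the K3 fibrations of \cite{GW}.

\item Li \cite{Li19} constructed incomplete Calabi--Yau metrics on the model $uv=1-z_1-z_2$, and proposed a renormalization flow for their coupling constants. Formula \eqref{eq:drift} is a counterpart of that flow for the metrics of the compact manifolds $X_t$, and his picture motivated Lemma~\ref{lem:drift}.

\item Yuan \cite{Yua} recently found an obstruction to global special Lagrangian fibrations for an incomplete metric on $(\C^*)^2$ which is not Ricci-flat. Theorem~\ref{thmA} concerns the compact Ricci-flat setting of the original conjecture.
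\end{enumerate}

\end{document}
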